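# Faithfulness of top local cohomology, and conjectures of Hochster–Jeffries and Hellus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the top local cohomology module of a Noetherian domain containing a field, with support in any proper ideal, is faithful. This answers a question of Hochster and Jeffries. For a local domain of mixed characteristic $(0,p)$, the module is either faithful or killed by a power of $p$. We deduce, in all characteristics, the Hochster–Jeffries conjecture that cohomological dimension persists in solid algebras. We also determine the associated primes of the Matlis dual of top local cohomology over every Noetherian local ring, which proves Hellus's conjecture for rings containing a field. The proofs use differential operators between different modules over a singular ring.

## 1. Introduction

Let $R$ be a commutative Noetherian ring and $I$ a proper ideal. For an $R$-module $M$ put
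$$\operatorname{cd}(I,M)=\sup\{i: H^i_I(M)\ne0\}.$$
The *top local cohomology module* is $H^c_I(R)$, where $c=\operatorname{cd}(I,R)$. When $R$ is local, $E$ denotes the injective hull of the residue field and $D(-)=\operatorname{Hom}_R(-,E)$.

### 1.1 The problems and the best previous results

**Faithfulness.** Hochster [Ho2, Question 6] asked whether the top local cohomology module of a local domain is faithful. The question grew out of Lynch's conjecture [Lyn] that $\dim R/\operatorname{Ann}H^c_I(R)=\dim R$ for local $R$. That conjecture fails for some rings that are not equidimensional [Bah, SW].

In mixed characteristic the answer to Hochster's question is no. Datta, Switala and Zhang [DSZ] found a top local cohomology module of $\mathbb Z_2[[x_0,\dots,x_5]]$ that is killed by $2$. They also showed that, over a polynomial or power series ring over a mixed characteristic DVR, a nonzero annihilator is generated by a power of the uniformizer. The remaining problem is the following.

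> **Question** (Hochster–Jeffries [HJ, Question 1.1]). If $R$ is a domain containing a field, must $H^c_I(R)$ be faithful?

The answer was known to be yes for regular rings [HK, Lyu] and strongly $F$-regular rings [BE]. Hochster and Jeffries proved it for pure subrings of regular domains containing a field. They also proved it in characteristic $p$ when $I$ is generated up to radical by $c$ elements, and left even that case open in characteristic zero. Other special cases are listed in [HJ], and bounds for the annihilator are given in [F].

**Persistence.** A module or algebra $W$ over a domain $R$ is *solid* if $\operatorname{Hom}_R(W,R)\neq0$.

> **Conjecture** (Hochster–Jeffries [HJ, Conjecture 3.1]). If $R$ is a Noetherian domain and $W$ is a solid $R$-algebra, then $\operatorname{cd}(IW,W)=\operatorname{cd}(I,R)$.

They proved this when $W$ is module-finite, and observed that it holds whenever $H^c_I(R)$ is faithful.

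**Matlis duals.** Motivated by a criterion for set-theoretic complete intersections, Hellus made the following conjecture; see [He1, §1.2].

> **Conjecture $(*)$** (Hellus). If $R$ is local and $I=(x_1,\dots,x_c)$ with $c\ge1$, then
> $$\operatorname{Ass}D(H^c_I(R))=\{P\in\operatorname{Spec}R: H^c_I(R/P)\ne0\}.$$

For $R=k[[X_1,\dots,X_n]]$ and $I=(X_1,\dots,X_c)$, this was known for $c=1$ and for $c\ge n-1$. The case $c=n-2$ is posed as an open question in [He2, §2].

For regular local rings containing a field and $I\neq0$, the zero ideal is associated to $D(H^i_I(R))$ whenever this module is nonzero. This is due to Lyubeznik and Yıldırım [LY] in characteristic $p$, and to Mahmutçepoğlu [Mah] in characteristic zero. Those theorems cover every degree $i$, but only the zero ideal of a regular ring. In mixed characteristic, $(*)$ fails for the example of [DSZ].

### 1.2 New results

**Theorem A.** *Let $R$ be a Noetherian ring containing a field, $I$ a proper ideal, and $c=\operatorname{cd}(I,R)$.*

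1. *For a homomorphism $u:M\to N$ of finitely generated modules, $H^c_I(u)=0$ if and only if $H^c_I(u(M))=0$.*
2. *If $R$ is a domain, then $H^c_I(R)$ is faithful.*
3. *Let $M\ne IM$ be finitely generated and $t=\operatorname{cd}(I,M)$. Let $0=\bigcap N_i$ be a primary decomposition in $M$, with $N_i$ being $P_i$-primary. Then*
$$\operatorname{Ann}H^t_I(M)=\bigcap_{\operatorname{cd}(I,R/P_i)=t}\operatorname{Ann}(M/N_i).$$

*In particular, $\operatorname{Ann}H^c_I(R)$ has height zero, and Lynch's conjecture holds for every equidimensional local ring containing a field.*

**Theorem B.** *Let $R$ be any Noetherian ring, $I$ a proper ideal, $c=\operatorname{cd}(I,R)$ and $H=H^c_I(R)$.*

1. *The ideal $\operatorname{Ann}H$ has height at most one.*
2. *Suppose $R$ is a local domain of mixed characteristic $(0,p)$. Then $H$ is either faithful or killed by a power of $p$. In the second case, $\sqrt{\operatorname{Ann}H}$ is the intersection of those minimal primes $P$ of $pR$ for which $H^c_I(R/P)\ne0$.*

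The bound in (1) is attained by the example of [DSZ].

**Theorem C.** *Let $R$ be a Noetherian domain of any characteristic, $I$ a proper ideal, and $W$ a solid $R$-module. Then $\operatorname{cd}(I,W)=\operatorname{cd}(I,R)$. In particular, the Hochster–Jeffries conjecture is true.*

For an integer $c\ge\operatorname{cd}(I,R)$, define
$$\Sigma=\{P\in\operatorname{Spec}R:\ \text{no integer that is nonzero in }R/P\text{ annihilates }H^c_I(R/P)\}.$$
If $R/P$ contains a field, such integers are units in $R/P$. In that case $P\in\Sigma$ simply means $H^c_I(R/P)\neq0$.

**Theorem D.** *Let $R$ be any Noetherian local ring, $I$ a proper ideal, and $c\ge\max\{1,\operatorname{cd}(I,R)\}$. For every finitely generated module $M$,*
$$\operatorname{Ass}D(H^c_I(M))=\Sigma\cap\operatorname{Supp}M.$$
*In particular, Conjecture $(*)$ holds for every Noetherian local ring containing a field.*

Theorem D does not restrict the number of generators of $I$. It also gives the exact correction to $(*)$ in mixed characteristic.

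### 1.3 The method

Following Yekutieli [Y], we consider differential operators between different modules. He shows that a differential operator between *any two modules* on a possibly singular scheme has a dual operator, compatibly with composition. His construction takes place in complete local rings and uses coefficient fields and Taylor expansions. We use an analogous property of the functor $H^c_I$, which we prove directly.

Earlier applications of differential operators to annihilators [Lyu, BE, DSZ] use operators $R\to R$, and a singular ring may have too few of these. We use operators $R\to R/Q$, which are always plentiful. They are relatives of the Noetherian operators of Ehrenpreis and Palamodov. The Frobenius-linear maps used in [HJ] are a characteristic $p$ precursor.

For a complete local domain containing a field, the argument runs as follows. Choose $Q$ maximal with $H^c_I(R/Q)\ne0$. Given $f\neq0$, we find a differential operator $\lambda:R\to R/Q$ such that $\lambda\circ f$ is nonzero and $R$-linear. Maximality of $Q$ makes $H^c_I(\lambda)\circ f$ surjective, so $f$ does not kill $H^c_I(R)$.

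The last step in the proof of Theorem D is the Baire category argument of [Mah], adapted to singular rings.

## 2. Preliminaries

We use the following standard facts [BS]. Local cohomology is computed by the Čech complex on generators of $I$. Fix $c\geq\operatorname{cd}(I,R)$ and write
$$F=H^c_I(-).$$
Then $H^i_I$ vanishes on all modules for $i>c$. Hence $F$ is right exact, and $F(M)=F(R)\otimes_RM$ naturally in $M$.

If $R'$ is a Noetherian $R$-algebra, then $\operatorname{cd}(IR',R')\le c$, and $F=H^c_{IR'}$ on $R'$-modules. Moreover $F(M\otimes_RR')=F(M)\otimes_RR'$ naturally. We therefore keep the letter $F$ after a change of rings.

Let $Z$ be a multiplicatively closed set of integers containing $1$. Call a module *$Z$-bounded* if some element of $Z$ annihilates it. This property passes to submodules, quotients and extensions.

**Lemma 1.** *Suppose $F(R/\mathfrak a)$ is not $Z$-bounded. Then there is a prime $Q\supseteq\mathfrak a$ such that $F(R/Q)$ is not $Z$-bounded, while $F(R/\mathfrak b)$ is $Z$-bounded for every ideal $\mathfrak b\supsetneq Q$. No element of $Z$ maps into $Q$.*

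*Proof.* Let $Q\supseteq \mathfrak a$ be maximal among ideals for which $F(R/Q)$ is not $Z$-bounded. Since $Q$ kills $F(R/Q)$, no element of $Z$ maps into $Q$. In particular $Q\ne R$.

Suppose $xy\in Q$ with $x,y\notin Q$. Applying $F$ to the exact sequence
$$R/(Q+yR)\xrightarrow{\,x\,}R/Q\to R/(Q+xR)\to0$$
shows that $F(R/Q)$ is $Z$-bounded, a contradiction. So $Q$ is prime. ∎

The next lemma is a well-known consequence of Gruson's theorem. We include a short proof.

**Lemma 2.** *Let $M$ be finitely generated. Then $F(M)\ne0$ if and only if $F(R/P)\neq0$ for some $P\in\operatorname{Supp}M$. In that case $P$ can be taken minimal in $\operatorname{Supp}M$.*

*Proof.* If $F(R/P)=0$ for all $P\in\operatorname{Supp}M$, a prime filtration gives $F(M)=0$.

Conversely, let $P\in\operatorname{Supp}M$ with $F(R/P)\ne0$. Take $Q\supseteq P$ from Lemma 1 with $Z=\{1\}$. Since $Q\in\operatorname{Supp}M$, there is a nonzero map $M\to R/Q$. Its cokernel is killed by $F$, so $F(M)$ surjects onto $F(R/Q)\ne0$.

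The last assertion holds because $F(R/P')$ surjects onto $F(R/P)$ for $P'\subseteq P$. ∎

## 3. Differential operators

For an additive map $\lambda:M\to N$ of $R$-modules and $r\in R$, put
$$[\lambda,r](m)=\lambda(rm)-r\lambda(m).$$
The map $\lambda$ is a *differential operator of order $\le0$* if it is $R$-linear. It has *order $\le n$* if every $[\lambda,r]$ has order $\le n-1$. Composites of differential operators are differential operators, because $[\lambda'\lambda,r]=\lambda'[\lambda,r]+[\lambda',r]\lambda$.

The following lemma is standard.

**Lemma 3.** *A differential operator $\lambda:M\to N$ induces an additive map $F(\lambda):F(M)\to F(N)$. This assignment respects composition, and gives the usual map when $\lambda$ is $R$-linear.*

*Proof.* Let $x\in R$. We first prove a uniqueness statement: a differential operator $\eta$ from $M_x$ to an $R_x$-module is zero if it vanishes on the image of $M$. Indeed, $[\eta,x]$ also vanishes on that image, so $[\eta,x]=0$ by induction on the order. Hence $x^k\eta(m/x^k)=\eta(m/1)=0$, and $\eta=0$.

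Next we extend $\lambda$, of order $\le n$, to $M_x$. Let $J$ be the kernel of the multiplication map $R\otimes_{\mathbb Z}R\to R$. It is generated by the elements $1\otimes r-r\otimes1$. Put
$$\mathcal P=(R\otimes_{\mathbb Z}M)/J^{n+1}(R\otimes_{\mathbb Z}M).$$
Then $\lambda$ factors as
$$M\xrightarrow{\ m\mapsto1\otimes m\ }\mathcal P\xrightarrow{\ r\otimes m\mapsto r\lambda(m)\ }N.$$
The first map is linear for the action of $1\otimes R$, and the second for the action of $R\otimes1$.

The elements $1\otimes x$ and $x\otimes1$ differ by a nilpotent modulo $J^{n+1}$. So inverting either one gives the same module $\mathcal P_x$. The composite $\lambda_x:M_x\to\mathcal P_x\to N_x$ extends $\lambda$. It has order $\le n$ because $J^{n+1}\mathcal P_x=0$.

By uniqueness, these extensions commute with the maps $M_x\to M_{xy}$, respect composition, and are the usual localizations for linear $\lambda$. They therefore define maps of Čech complexes with the required properties. ∎

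**Lemma 4.** *Let $R$ be a complete Noetherian local ring and $Q$ a prime. Assume that $R$ contains a field, or that $R/Q$ has characteristic zero. Let $N$ be finitely generated, and let $y\in N$ have nonzero image in $N_Q$. Then there is a differential operator $\lambda:N\to R/Q$ with $\lambda(y)\ne0$.*

*Proof.* Put $S=R/Q$. By Cohen's structure theorem there is a local surjection
$$A=C[[X_1,\dots,X_e]]\to R.$$
Here $C$ is a field if $R$ contains a field, and otherwise $C$ is a complete DVR whose uniformizer is a prime number $p$. In both cases $S$ is flat over $C$. In the second case this holds because $p\ne0$ in the domain $S$.

Consider the map $A\to S[[X]]$ that extends $C\to S$ and sends each $X_i$ to $X_i$. For all $n$, the ring $S[[X]]/(X)^n=S\otimes_CA/(X)^n$ is flat over $A/(X)^n$. So $A\to S[[X]]$ is flat, by the local flatness criterion [Mat, Theorem 22.3]. Put
$$T=S[[X]]\otimes_AR.$$
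This is a quotient of $S[[X]]$, hence Noetherian. It comes with ring maps $\alpha:R\to T$ and $\beta:S\to T$, and $\alpha$ is flat.

Let $\xi_i$ be the image of $X_i$ under $A\to R\to S$. Since $S$ is complete, evaluation at $X_i=\xi_i$ defines an $S$-algebra map $S[[X]]\to S$. On $A$ it agrees with $A\to R\to S$. It therefore induces $\mu:T\to S$ with
$$\mu\beta=\mathrm{id}_S,\qquad\mu\alpha(r)=\bar r,$$
where $\bar r$ is the class of $r$ in $S$. The ideal $\Delta=\ker\mu$ is prime, and $\alpha^{-1}(\Delta)=Q$. Thus $R_Q\to T_\Delta$ is flat and local, hence faithfully flat.

Define the Taylor expansion of order $n$ by
$$N_n=(T/\Delta^{n+1})\otimes_{R,\alpha}N,\qquad d_n:N\to N_n,\quad m\mapsto1\otimes m.$$
Regard $N_n$ as an $S$-module, and so as an $R$-module, *through $\beta$*. It is finitely generated over $S$, because each $\Delta^j/\Delta^{j+1}$ is finitely generated over $T/\Delta=S$. Each commutator with an element $r\in R$ multiplies $d_n$ by $\alpha(r)-\beta(\bar r)\in\Delta$. So $d_n$ is a differential operator of order $\le n$.

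By faithful flatness, $1\otimes y\ne0$ in the finitely generated $T_\Delta$-module $T_\Delta\otimes_RN$. By Krull's intersection theorem, $d_n(y)$ has nonzero image in $(N_n)_\Delta$ for some $n$. Since $\beta(S\setminus\{0\})\subseteq T\setminus\Delta$, the element $d_n(y)$ is not $S$-torsion.

As $N_n$ is finitely generated over the domain $S$, there is an $S$-linear map $\theta:N_n\to S$ with $\theta(d_n(y))\ne0$. Take $\lambda=\theta d_n$. ∎

**Proposition 5.** *Let $R$ and $Q$ be as in Lemma 4. Let $u:M\to N$ be a homomorphism of finitely generated modules with $F(u)=0$ and $u_Q\ne0$. Then $F(R/Q)\cong F(R/\mathfrak b)$ for some ideal $\mathfrak b\supsetneq Q$.*

*Proof.* By Lemma 4 there is a differential operator $\lambda:N\to R/Q$ with $\lambda u\ne0$. Choose one for which $\lambda u$ has the least possible order.

Since $u$ is linear, $[\lambda u,r]=[\lambda,r]u$ for all $r\in R$. If $\lambda u$ were not linear, some $[\lambda,r]u$ would be nonzero and of smaller order. So $\lambda u:M\to R/Q$ is a nonzero $R$-linear map. Its cokernel is $R/\mathfrak b$ with $\mathfrak b\supsetneq Q$.

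By Lemma 3, $F(\lambda u)=F(\lambda)F(u)=0$. Right exactness now gives $F(R/Q)\cong F(R/\mathfrak b)$. ∎

## 4. The main technical theorem

**Theorem 6.** *Let $R$ be a Noetherian local ring and $c\ge\operatorname{cd}(I,R)$. Let $P\in\Sigma$, and let $\ell\geq 0$ be the characteristic of $R/P$. If $u:M\to N$ is a homomorphism of finitely generated modules with $F(u)=0$, then*
$$u(M)_P\subseteq\ell N_P.$$
*In particular, $F(R/P)$ is a faithful $R/P$-module, and $\operatorname{Ann}F(R)\subseteq P$.*

*Proof.* Tensoring with $R/\ell R$ preserves the hypotheses. So assume $\ell=0$ in $R$. We must show $u(M)_P=0$.

Let $Z$ be the set of integers that are nonzero in $R/P$. By faithful flatness of the completion $\widehat R$, the module
$$F(\widehat R/P\widehat R)=F(R/P)\otimes_R\widehat R$$
is not $Z$-bounded. Let $Q\supseteq P\widehat R$ be a prime of $\widehat R$ given by Lemma 1.

If $\ell>0$, then $\widehat R$ contains $\mathbb F_\ell$. If $\ell=0$, then $\widehat R/Q$ has characteristic zero, since no element of $Z$ maps into $Q$. In either case Proposition 5 is available for $\widehat R$ and $Q$.

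Put $\hat u=u\otimes\widehat R$, so that $F(\hat u)=0$. If $\hat u_Q\ne0$, then $F(\widehat R/Q)\cong F(\widehat R/\mathfrak b)$ for some $\mathfrak b\supsetneq Q$. The right side is $Z$-bounded and the left side is not. Hence $\hat u_Q=0$.

The map $R_{Q\cap R}\to\widehat R_Q$ is faithfully flat, so $u(M)_{Q\cap R}=0$. Since $P\subseteq Q\cap R$, we get $u(M)_P=0$.

For the last assertions, take $u$ to be multiplication by $f\in R$ on $R/P$. This shows that $fF(R/P)=0$ implies $f\in P$. Finally, $F(R/P)$ is a quotient of $F(R)$. ∎

## 5. Annihilators

**Proof of Theorem A.**

(1) The map $F(u)$ factors through $F(u(M))$, which gives one implication.

Suppose $F(u)=0$ and $F(u(M))\ne0$. After localizing at a maximal ideal in the support of $F(u(M))$, we may assume $R$ is local. Lemma 2 gives $P\in\operatorname{Supp}u(M)$ with $F(R/P)\ne0$. Since $R$ contains a field, $P\in\Sigma$, and the characteristic $\ell$ of $R/P$ is zero in $R$. Theorem 6 gives $u(M)_P=0$, a contradiction.

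(2) If $f\neq0$, then $fR\cong R$, so $F(fR)\neq0$. By (1), multiplication by $f$ is nonzero on $F(R)$.

(3) Replace $R$ by $R/\operatorname{Ann}M$. Then $\operatorname{Supp}M=\operatorname{Spec}R$, so Lemma 2 gives $\operatorname{cd}(I,R)=t$. Take $F=H^t_I$, and let
$$G=\{i:F(R/P_i)\ne0\}=\{i:\operatorname{cd}(I,R/P_i)=t\}.$$
By (1), an element $f$ kills $F(M)$ if and only if $F(fM)=0$.

If $fM\not\subseteq N_i$ for some $i\in G$, then $fM$ has nonzero image in $M/N_i$. Hence $P_i\in\operatorname{Supp}fM$, and $F(fM)\neq0$ by Lemma 2.

If $fM\subseteq N_i$ for all $i\in G$, then $fM$ embeds in $\bigoplus_{i\notin G}M/N_i$. Every minimal prime of $fM$ is then some $P_i$ with $i\notin G$, so $F(fM)=0$ by Lemma 2. This proves the formula.

Finally, take $M=R$ for the original ring. By Lemma 2 some minimal prime $P$ of $R$ has $H^c_I(R/P)\ne0$. The formula gives $\operatorname{Ann}H^c_I(R)\subseteq P$. If $R$ is local and equidimensional, then $\dim R/P=\dim R$, which gives Lynch's equality. ∎

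**Proof of Theorem B.**

(1) It suffices to find a prime of height at most one containing $\operatorname{Ann}H$. Localizing at a maximal ideal in $\operatorname{Supp}H$, we may assume $R$ is local.

Choose a minimal prime $P_0$ with $F(R/P_0)\ne0$. If $P_0\in\Sigma$, then $\operatorname{Ann}H\subseteq P_0$ by Theorem 6.

Otherwise the nonzero module $F(R/P_0)$ is killed by a nonzero integer. So some prime number $p$ does not act surjectively on it. It is a quotient of $H$, hence $F(R/pR)=H/pH\ne0$. By Lemma 2 some minimal prime $P$ of $pR$ has $F(R/P)\ne0$. Since $R/P$ contains $\mathbb F_p$, we have $P\in\Sigma$. Thus $\operatorname{Ann}H\subseteq P$, and $\operatorname{ht}P\le1$ by the principal ideal theorem.

(2) If $(0)\in\Sigma$, then $H$ is faithful by Theorem 6. Otherwise $H$ is killed by a nonzero integer, and hence by some $p^n$. Assume this.

Each minimal prime $P$ of $pR$ with $F(R/P)\ne0$ lies in $\Sigma$, so it contains $\operatorname{Ann}H$.

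Conversely, let $f$ lie in all these primes, and put $\bar R=R/p^nR$. For large $k$, the element $f$ is a nonzerodivisor on $f^k\bar R$. Let $P'$ be a minimal prime of the module $f^k\bar R$. Then $p\in P'$ and $f\notin P'$. So $P'$ contains a minimal prime $P$ of $pR$ with $f\notin P$. By the choice of $f$ we have $F(R/P)=0$, and therefore $F(R/P')=0$.

Lemma 2 gives $F(f^k\bar R)=0$. Hence $f^k$ kills $F(\bar R)=H/p^nH=H$. ∎

## 6. Solid modules

**Proof of Theorem C.** Let $c=\operatorname{cd}(I,R)$. We must show $F(W)\ne0$.

We first reduce to the normal case. Choose a maximal ideal $\mathfrak m$ with $F(R_{\mathfrak m})\ne0$. Then $F(\widehat{R_{\mathfrak m}})\ne0$. By Lemma 2, some quotient $R_1$ of $\widehat{R_{\mathfrak m}}$ by a minimal prime has $F(R_1)\ne0$. By flatness, $R\to R_1$ is injective.

The normalization $R'$ of the complete local domain $R_1$ is module-finite over $R_1$ [SH, Theorem 4.3.4]. Lemma 2, applied over $R_1$, gives $F(R')\neq0$. Since $R\subseteq R'$, the module $W\otimes_RR'$ is solid over $R'$. Also $F(W\otimes_RR')=F(W)\otimes_RR'$. So we may replace $R$ by $R'$ and assume $R$ is normal.

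By Theorem B(1), $\operatorname{Ann}F(R)$ lies in a prime $P$ of height at most one. The ring $R_P$ is a field or a DVR.

Let $\varphi:W\to R$ be nonzero, with image $\mathfrak a$. Then $\mathfrak a_P\cong R_P$. Since
$$\operatorname{Hom}_R(\mathfrak a,R)_P=\operatorname{Hom}_{R_P}(\mathfrak a_P,R_P),$$
there is a map $\rho:\mathfrak a\to R$ whose image is not contained in $P$. Choose $w\in W$ with $r=\rho\varphi(w)\notin P$.

Multiplication by $r$ factors as
$$R\xrightarrow{\,1\mapsto w\,}W\xrightarrow{\,\rho\varphi\,}R.$$
It is nonzero on $F(R)$, because $r\notin P$. Hence $F(W)\ne0$. ∎

## 7. Associated primes of the Matlis dual

We use three published results.

- **Chevalley's lemma** [Mat, Exercise 8.7]. Let $(R,\mathfrak m)$ be a complete Noetherian local ring, and let $J_1\supseteq J_2\supseteq\cdots$ be ideals with intersection $J$. For every $k$, we have $J_n\subseteq J+\mathfrak m^k$ for large $n$.
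- **Hochster's theorem** [Ho1]. A reduced excellent local ring $(B,\mathfrak n)$ is approximately Gorenstein. That is, every $\mathfrak n^k$ contains an $\mathfrak n$-primary ideal $\mathfrak q$ such that $B/\mathfrak q$ has one-dimensional socle.
- **Existence of valuations** [SH, Theorem 6.3.3]. A Noetherian local domain that is not a field is dominated by a DVR of its fraction field.

**Proof of Theorem D.** Put $H=F(R)$. We have $D(F(M))=\operatorname{Hom}_R(M,D(H))$, and the associated primes of this module are $\operatorname{Supp}M\cap\operatorname{Ass}D(H)$. So it suffices to prove $\operatorname{Ass}D(H)=\Sigma$.

Suppose $P=\operatorname{Ann}\varphi$ is prime, with $\varphi\in D(H)$. Then $\varphi$ factors through $H/PH=F(R/P)$. An integer that kills $F(R/P)$ therefore kills $\varphi$, and so is zero in $R/P$. Hence $P\in\Sigma$.

Conversely, let $P\in\Sigma$. We construct an element of $D(H)$ with annihilator $P$.

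**Step 1: reduction to a complete domain.** The Matlis dual of $F(R/P)$ over $R/P$ is the submodule $(0:_{D(H)}P)$. So assume $R$ is a domain and $P=0$. Let $Z$ be the set of integers that are nonzero in $R$.

The module $F(\widehat R)$ is not $Z$-bounded. By Lemma 1 and right exactness, some quotient $R_1$ of $\widehat R$ by a minimal prime has $F(R_1)$ not $Z$-bounded. The map $R\to R_1$ is injective by flatness. The Matlis dual of $F(R_1)$ over $R_1$ is a submodule of
$$\operatorname{Hom}_{\widehat R}(H\otimes_R\widehat R,E)=D(H).$$
An element with zero annihilator in $R_1$ has zero annihilator in $R$.

So assume $(R,\mathfrak m)$ is a complete local domain and $H$ is not $Z$-bounded. Let $Q$ be given by Lemma 1. The integers that are nonzero in $R/Q$ are exactly those in $Z$. Thus $Q\in\Sigma$, and $R$ and $R/Q$ have the same characteristic.

Since $c\ge1$ and $F(R/Q)\neq0$, we have $I\not\subseteq Q$. Fix $a\in I\setminus Q$. As $a$ is a nonzero nonunit, $R$ is not a field.

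**Step 2: a topology.** Let $L$ be a quotient of $H$. It is countably generated, being a subquotient of a term of the Čech complex. Write $L=\bigcup_jL_j$ as an increasing union of finitely generated submodules.

Give $D(L)=\varprojlim D(L_j)$ the inverse limit of the discrete topologies. This makes $D(L)$ a completely metrizable group, so Baire's theorem applies. The submodules
$$U_j=\{\varphi:\varphi|_{L_j}=0\}$$
form a basis of neighborhoods of zero, and multiplication by any element of $R$ is continuous. Each $L_j$ is killed by a power of $I$. Hence
$$\text{for each } j \text{ there is } e \text{ with } a^eD(L)\subseteq U_j.\tag{1}$$

**Step 3: elements with prescribed primary annihilator.** Let $\mathfrak q$ be a $Q$-primary ideal such that $R_Q/\mathfrak qR_Q$ has one-dimensional socle. We claim that some $\psi\in D(H)$ has $\operatorname{Ann}\psi=\mathfrak q$.

Choose $s\in R$ whose image generates that socle. Then $Qs\subseteq\mathfrak qR_Q\cap R=\mathfrak q$. Put $L=F(R/\mathfrak q)=H/\mathfrak qH$. We first find $\psi\in D(L)$ with
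$$zs\psi\ne0\quad\text{for all }z\in Z.\tag{2}$$

If there is none, then $D(L)$ is the union of the countably many closed subgroups $\ker(zs)$. By Baire's theorem one of them is open. By (1), some $zsa^e$ kills $D(L)$, and therefore kills $L$.

Apply Theorem 6 to the prime $Q$ and to multiplication by $zsa^e$ on $R/\mathfrak q$. Since $R$ and $R/Q$ have the same characteristic, it gives $zsa^e\in\mathfrak qR_Q$. But $z$ and $a$ are units in $R_Q$, and $s\notin\mathfrak qR_Q$. This contradiction proves that $\psi$ exists.

View $\psi$ in $D(H)$. It is killed by $\mathfrak q$. Suppose it is also killed by some $f\notin\mathfrak q$. Then $f$ generates a nonzero ideal of $R_Q/\mathfrak qR_Q$, which must contain the socle. So $gs\in fR+\mathfrak q$ for some $g\notin Q$.

It follows that $s\psi$ is killed by $\mathfrak b=Q+gR$, and so factors through $F(R/\mathfrak b)$. This module is $Z$-bounded by the choice of $Q$, contradicting (2). Hence $\operatorname{Ann}\psi=\mathfrak q$.

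**Step 4: an element with zero annihilator.** Let $v$ be the normalized valuation of a DVR dominating $R$. For an ideal $J$ put $v(J)=\min_{r\in J}v(r)$, with $v(0)=\infty$. Then $v(\mathfrak m^k)\ge k$.

For $\varphi\in D(H)$ put $w(\varphi)=v(\operatorname{Ann}\varphi)$. The product of the annihilators of two elements kills their difference, so
$$w(\varphi-\varphi')\le w(\varphi)+w(\varphi').\tag{3}$$
Use the topology of Step 2 with $L=H$. We show that
$$G_k=\{\varphi\in D(H):w(\varphi)>k\}$$
is open and dense for every $k\ge0$.

*Openness.* Let $\varphi\in G_k$. The ideals $J_j=\operatorname{Ann}(\varphi|_{L_j})$ decrease, with intersection $\operatorname{Ann}\varphi$. By Chevalley's lemma, $J_j\subseteq\operatorname{Ann}\varphi+\mathfrak m^{k+1}$ for some $j$. Thus $v(J_j)>k$. Every element of $\varphi+U_j$ has annihilator contained in $J_j$, so $\varphi+U_j\subseteq G_k$.

*Density.* Fix $\varphi\in D(H)$ and $j$. The symbolic powers $Q^{(n)}=Q^nR_Q\cap R$ have zero intersection, by Krull's theorem and because $R$ is a domain. By Chevalley's lemma, $Q^{(n)}\subseteq\mathfrak m^{2k+1}$ for some $n$.

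The ring $R_Q$ is an excellent local domain. Hochster's theorem therefore gives an ideal $\mathfrak q\subseteq Q^{(n)}$ as in Step 3. (If $Q=0$, take $\mathfrak q=0$.) Choose $\psi$ with $\operatorname{Ann}\psi=\mathfrak q$.

By (1), $\psi'=a^e\psi\in U_j$ for some $e$. Since $\mathfrak q$ is $Q$-primary and $a\notin Q$, we still have $\operatorname{Ann}\psi'=\mathfrak q$. So $w(\psi')>2k$. By (3), at least one of $\varphi$ and $\varphi+\psi'$ lies in $G_k$. Both lie in $\varphi+U_j$, which proves density.

By Baire's theorem there is $\varphi\in\bigcap_kG_k$. Then $w(\varphi)=\infty$, that is, $\operatorname{Ann}\varphi=0$. This proves $\operatorname{Ass}D(H)=\Sigma$.

Finally, if $I=(x_1,\dots,x_c)$, then $c\geq\operatorname{cd}(I,R)$. If $R$ also contains a field, then $\Sigma=\{P:H^c_I(R/P)\ne0\}$. This is Conjecture $(*)$. ∎
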